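\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
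\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[The Generalised Superelliptic Equation]{The Generalised Superelliptic
Equation for a Positive Proportion of Cubic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that, for a positive proportion of primitive integral binary cubic
  forms~$F$, the equation $F(x,y) = z^n$ has only finitely many solutions
  $(x,y,z,n)$ with $x$, $y$ coprime and $n \ge 4$, although it is everywhere
  locally soluble for every~$n$. The proof uses Frey representations of
  dimension three.
\end{abstract}

\maketitle


\section{Introduction}

Let $F \in \Z[x,y]$ be a binary cubic form, irreducible over~$\Q$, with
discriminant~$\Delta$. We study the \emph{generalised superelliptic equation}
\begin{equation}\label{eqn:main}
  F(x,y) = z^n, \qquad \gcd(x,y) = 1,
\end{equation}
in which the exponent is one of the unknowns. We call $F$ \emph{primitive} if
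its coefficients are coprime. For a given~$n$, we call \eqref{eqn:main}
\emph{everywhere locally soluble} if it has a solution in~$\Z_q$ with
$z \neq 0$ for every prime~$q$. Darmon and Granville~\cite{DG} showed that
there are finitely many integer solutions for each fixed $n \ge 4$. The
$abc$ conjecture implies that there are finitely many with $|z| > 1$ for all
$n \ge 4$ taken together.

The first irreducible cubic forms for which this is known were found by
Bennett and Dahmen~\cite{BD}. They prove finiteness whenever the Thue--Mahler
equation
\begin{equation}\label{eqn:TM}
  F(x,y) \in \Z[1/(2\Delta)]^\times
\end{equation}
has no integer solutions. They verify this hypothesis for some infinite
families, and argue heuristically that it holds for almost all cubic forms.
To our knowledge it has remained open whether finiteness holds even for a
positive proportion of primitive forms. (Primitivity rules out easy examples
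such as $2F_0$, where $F_0$ takes only odd values at coprime pairs.) We answer
this question.

\begin{thm}\label{thm:main}
  Let $M = 69^{25}$. Let $F$ be an irreducible integral binary cubic form of
  negative discriminant such that
  \begin{equation}\label{eqn:cong}
    F \equiv x^2 y + x y^2 \pmod{2}, \qquad
    F \equiv x^2 y + M y^3 \pmod{69 M}.
  \end{equation}
  Then \eqref{eqn:main} has only finitely many solutions in integers
  $x$, $y$, $z$, $n$ with $n \ge 4$.
\end{thm}

\begin{cor}\label{cor:main}
  Order the $\GL_2(\Z)$-classes of irreducible integral binary cubic forms
  by~$|\Delta|$. A positive proportion of them are primitive and have the
  property that \eqref{eqn:main} is everywhere locally soluble for every~$n$,
  but has only finitely many integer solutions $(x,y,z,n)$ with $n \ge 4$.
\end{cor}

The proportion we obtain is very small, and we do not prove the prediction for
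almost all forms. The proof is not effective, as it uses Faltings' theorem.

One might hope to get Corollary~\ref{cor:main} from the criterion of~\cite{BD}.
Indeed, Akhtari and Bhargava~\cite{AB} show that a positive proportion of cubic
forms represent~$1$ locally but not globally. Their argument needs an absolute
bound for the number of solutions, and the known bounds for~\eqref{eqn:TM} grow
with the number of primes dividing~$\Delta$.

Our proof avoids~\eqref{eqn:TM}. The first congruence in~\eqref{eqn:cong}
forces $z$ to be even. It is a familiar principle, see \cite[\S 4.3]{Serre},
that a prime exponent~$p$ is bounded if level lowering removes a fixed prime of
multiplicative reduction. This fails at~$2$ for the Frey curve of~\cite{BD},
which has $\ord_2(j) = 8 - 2p \ord_2(z)$. We use instead the representation
attached to the hypergeometric function
${}_3F_2(\frac19,\frac49,\frac79;1,1;s)$, from whose level the prime~$2$ does
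disappear. Most of the work lies in proving that it is automorphic. The use of
hypergeometric local systems as Frey representations, and of congruences
between them to propagate modularity, is due to Darmon~\cite{Darmon} in rank
two; see also~\cite{GP}. The use of fibres near a point of maximal unipotent
monodromy goes back to work on the Dwork family~\cite{HSBT}.


\section{Descent to Signature $(3,3,p)$}\label{sec:descent}

Suppose that $F$ is a counterexample to Theorem~\ref{thm:main}. In any
solution $z$ is even and non-zero, so a pair $(x,y)$ occurs with only finitely
many~$n$. Every $n \ge 4$ is a multiple of $4$, $6$, $9$ or a prime $p \ge 5$.
By~\cite{DG}, there is therefore an infinite set~$\cP$ of primes~$p$ for which
\eqref{eqn:main} has a solution with $n = p$. We fix one solution for each
$p \in \cP$, and discard finitely many elements of~$\cP$ whenever convenient.

A substitution in $\SL_2(\Z)$ with first column $(x,y)$ turns $F$ into a form
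$b_0 X^3 + b_1 X^2 Y + b_2 X Y^2 + b_3 Y^3$ with $b_0 = z^p$. Put
\[ H = b_1^2 - 3 b_0 b_2, \qquad G = 2 b_1^3 - 9 b_0 b_1 b_2 + 27 b_0^2 b_3 . \]
Then $H$ is the value at $(x,y)$ of the Hessian
$\frac14 (F_{xy}^2 - F_{xx} F_{yy})$, and $4H^3 = G^2 + 27 \Delta z^{2p}$.
By~\eqref{eqn:cong}, $\Delta$ is odd and
$\ord_3(\Delta) = \ord_{23}(\Delta) = 25$. Hence
$\delta = \sqrt{-27\Delta}$ generates a real quadratic field~$L$. Let
$A = G + \delta z^p$ and $A' = G - \delta z^p$, so that $A A' = 4 H^3$, and put
\[ s = \frac{2 \delta z^p}{A}, \qquad 1 - s = \frac{A'}{A} . \]
As $b_1$ is odd and $4 \mid b_0$, we find that $H$ is odd and
$A \equiv 2 \bmod 4$. So $s \in L \setminus \{0,1\}$, and
$\ord_v(s) = p \ord_v(z)$ for $v \mid 2$.

Let $q$ be $3$ or~$23$. If $q \mid x$, then \eqref{eqn:cong} gives
$2 \le \ord_q F(x,y) \le 25$, which is impossible for $p > 25$. Thus
$H \equiv x^2 \not\equiv 0 \bmod q$, and $A$ is a unit above~$q$. It follows
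that $\ord_v(s) = \ord_v(\delta) + p \ord_v(z)$ for $v \mid q$. Here $\delta$
is divisible by $3^{14}$ and by~$23^{12}$.

A prime dividing $z$ and $H$ divides $b_0$ and~$b_1$, and hence~$\Delta$. So a
place $v \nmid 6\Delta$ of~$L$ divides at most one of $z$, $A$, $A'$, and it
divides $A$ and~$A'$ to orders that are multiples of~$3$. By Chebotarev's
theorem we can choose a prime $q_0 \nmid 6\Delta$ with $q_0 \equiv 2 \bmod 3$
modulo which $F$ is irreducible. Then $q_0 \nmid z$. Also $q_0 \nmid H$,
because $-27\Delta$ is not a square modulo~$q_0$.

Finally we arrange that $p \nmid z$, using the Frey curve of~\cite{BD} in the
shape
\[ E \colon Y^2 = X^3 - 3 H X + G . \]
It has $c_4 = 144 H$ and discriminant $2^4 3^6 \Delta z^{2p}$. By the theorems
of Mazur~\cite{Mazur} and Ribet~\cite{Ribet} and modularity~\cite{BCDT}, $E[p]$
arises from a newform~$f$ of weight~$2$ and level dividing $2^8 3^5 \Delta^2$.
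Passing to an infinite subset of~$\cP$, we may assume that $f$ is independent
of~$p$. Fix any prime $q \nmid 6\Delta$. Modulo a prime above~$p$, the
coefficient $a_q(f)$ is congruent to $a_q(E)$ if $q \nmid z$, and to
$\pm(q+1)$ if $q \mid z$. Once $p$ is large in terms of~$q$, the Hasse bound
forces $q \nmid z$ and $a_q(f) = a_q(E)$. The cubic defining~$E$ has the roots
$3 b_0 \theta + b_1$, where $b_0 \theta^3 + b_1 \theta^2 + b_2 \theta + b_3 = 0$.
Hence for \emph{every} prime $q \nmid 6\Delta$, the number $a_q(f)$ is a
rational integer, and it is even if $F$ has a zero in $\PP^1(\F_q)$. If now
$p \mid z$, then $a_p(f)$ is even, while $a_p(f) \equiv \pm 1 \bmod p$ by
\cite[Proposition~3]{KO}. This contradicts $|a_p(f)| \le 2\sqrt{p}$.

We collect what will be needed later. Note that $414 = 2 \cdot 3^2 \cdot 23$.

\begin{prop}\label{prop:descent}
  If Theorem~\ref{thm:main} fails for~$F$, then for infinitely many primes~$p$
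  there is $s \in L \setminus \{0,1\}$ with the following properties at the
  finite places~$v$ of~$L$.
  \begin{enumerate}[\upshape (D1)]
    \item If $v \mid 414$, then $|s|_v < |414|_v^6$.
    \item The integer $\ord_v(s)$ is divisible by~$p$ if $v \mid 2$, and is
          prime to~$p$ if $v \mid 23$.
    \item If $v \nmid 6\Delta$, then $3 \mid \ord_v(1-s)$. If moreover
          $\ord_v(s) > 0$, then $p \mid \ord_v(s)$ and $v \nmid p$.
    \item If $v \mid q_0$, then $s$ and $1-s$ are units at~$v$.
  \end{enumerate}
\end{prop}


\section{Hypergeometric Sheaves}\label{sec:sheaves}

Number fields are taken inside~$\C$, and for each prime~$\ell$ we fix an
isomorphism $\iota \colon \Qbar_\ell \to \C$. We write $\eps$ for the
$\ell$-adic cyclotomic character, $c$ for complex conjugation and $G_k$ for the
absolute Galois group of a field~$k$. Frobenius elements are geometric.

Let $\alpha = (\alpha_1,\alpha_2,\alpha_3)$ be a triple of distinct non-zero
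elements of~$\Q/\Z$, with least common denominator~$N$. We work over
$R = \Z[\zeta_N, 1/(N\ell)]$, with coefficients in $\cO = \Z_\ell[\zeta_N]$. For
$a \in \frac1N \Z/\Z$, let $\cL_a(f)$ be the Kummer sheaf given by the character
$\tau \mapsto \iota^{-1}\bigl(\tau(f^{1/N})/f^{1/N}\bigr)^{Na}$, extended by
zero where $f$ vanishes. Define sheaves on $\Gm$, with coordinate~$s$, by
\begin{equation}\label{eqn:conv}
  \cH_1 = \cL_{\alpha_1}(1-s), \qquad
  \cH_{n+1} = R^1 \pr_! \bigl( \cH_n(t) \otimes \cL_{\alpha_{n+1}}(1 - s/t) \bigr),
\end{equation}
where $\pr(t,s) = s$. Let $\cH_\alpha$ be the restriction of
$\cH_3 \otimes \Qbar_\ell$ to $U = \PP^1_R \setminus \{0,1,\infty\}$. Up to a
constant twist, this is one of Katz's hypergeometric sheaves. We quote its
properties from \cite[\S\S 8.2, 8.4, 8.17]{Katz}.

\begin{thm}\label{thm:Katz}
  The sheaf $\cH_\alpha$ is lisse of rank~$3$, geometrically irreducible, and
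  pure of weight~$2$. Moreover:
  \begin{enumerate}[\upshape (H1)]
    \item Its stalk at~$s$ is $H^2_c$ of the torus $t_1 t_2 t_3 = s$ with
          coefficients in $\bigotimes_i \cL_{\alpha_i}(1 - t_i) \otimes \Qbar_\ell$,
          and the other groups $H^j_c$ vanish.
    \item Its local monodromy is tame. At~$0$ it is regular unipotent, at~$1$
          it is a pseudo-reflection with determinant
          $\cL_{\alpha_1+\alpha_2+\alpha_3}(1-s)$, and at~$\infty$ it is that
          of $\bigoplus_i \cL_{\alpha_i}(s)$.
  \end{enumerate}
\end{thm}

For a field $k \supseteq \Q(\zeta_N)$ and $s \in k \setminus \{0,1\}$, let
$V_\alpha(s)$ be the stalk at~$s$, as a representation of~$G_k$. Let
$\overline{V}_\alpha(s)$ be its semisimplified reduction. Over a number field,
(H1) expresses the Frobenius traces as character sums, which are independent
of~$\ell$. So the $V_\alpha(s)$ form a compatible system. By~(H1) again, the
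class of $\overline{V}_\alpha(s)$ is the Euler characteristic of the cohomology
of the reduced coefficient sheaf. Therefore
\begin{equation}\label{eqn:congruence}
  \overline{V}_\alpha(s) \cong \overline{V}_{\alpha'}(s)
  \quad \text{if $\alpha - \alpha'$ has $\ell$-power order,}
\end{equation}
over any field where both are defined. The traces of $\cH_{-\alpha}$ are the
complex conjugates of those of~$\cH_\alpha$. Purity and Chebotarev's theorem
thus give
\begin{equation}\label{eqn:dual}
  \cH_{-\alpha} \cong \cH_\alpha^\vee \otimes \eps^{-2} .
\end{equation}
In particular $V_\alpha(s)^c \cong V_\alpha(s)^\vee \otimes \eps^{-2}$ when $k$
is a CM field and $s$ is real.

Let $v \nmid N\ell$ be a finite place. If $s$ and $1-s$ are units at~$v$, then
$V_\alpha(s)$ is unramified at~$v$. If $s$ meets one of $0$, $1$, $\infty$ to
order $m > 0$ at~$v$, then Abhyankar's lemma shows that inertia at~$v$ acts
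through the $m$-th power of the local monodromy at that point.

Let $g_0$, $g_1$, $g_\infty$ be generators of local monodromy with
$g_0 g_1 g_\infty = 1$, acting on the reduction of a lattice in~$\cH_\alpha$.
Suppose that no $\alpha_i$ has $\ell$-power order, so that $1$ is not an
eigenvalue of~$g_\infty$. The rank of $g_1 - 1$ is at most one. If $g_0$ fixed
a plane pointwise, then $g_0$ and~$g_1$, and so $g_\infty$, would fix a
non-zero vector. If there were a proper non-zero invariant subspace, then $g_1$
would be trivial on it or on the quotient, and there $g_\infty = g_0^{-1}$
would be unipotent. Both are impossible, which proves the next statement.

\begin{prop}\label{prop:regular}
  If no $\alpha_i$ has $\ell$-power order, then $g_0$ is regular unipotent,
  and $g_0$, $g_1$, $g_\infty$ generate an irreducible subgroup
  of~$\GL_3(\Fbar_\ell)$.
\end{prop}


\section{Fibres Near $s = 0$}\label{sec:cusp}

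Let $k$ be a finite extension of some~$\Q_q$ that contains~$\zeta_N$. We allow
both $q \mid N$ and $q = \ell$. Put $\eta = |N|^2$, and let $D_n$ be the
$k$-analytic punctured disc $0 < |s| < \eta^n$. We use Berkovich's \'etale
cohomology; the comparison and base change theorems for compact supports hold
for all torsion coefficients \cite[\S\S 5.3, 7.1]{Berk}. We carry out
\eqref{eqn:conv} with coefficients in $\cO/\ell^m$, and construct sections
$e_n$ of $\cH_n$ over~$D_n$, compatibly in~$m$, each of which generates a free
$\cO/\ell^m$-module of rank one in every stalk.

The binomial series for $(1-s)^{1/N}$ converges for $|s| < \eta$. It
trivialises each $\cL_{\alpha_i}(1-s)$ there, by a section that we call~$u_i$.
We take $e_1 = u_1$. Given~$e_n$, let $\cG$ be the sheaf
$\cH_n(t) \otimes \cL_{\alpha_{n+1}}(1-s/t)$ on $\PP^1 \times D_{n+1}$, extended
by zero along $t = 0$ and $t = \infty$. The open sets
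\[ W_0 = \{ |t| < \eta^n \}, \qquad W_\infty = \{ |t| > |s|/\eta \} \]
cover $\PP^1 \times D_{n+1}$, and $e_n(t) \otimes u_{n+1}(s/t)$ is a section
of~$\cG$ on their intersection. Its Mayer--Vietoris boundary is a class in
$H^1(\PP^1 \times D_{n+1}, \cG)$. This defines the section~$e_{n+1}$.

On a geometric fibre of the projection to~$D_{n+1}$, the sets $W_0$
and~$W_\infty$ are discs, meeting in an annulus that avoids $t = 1$ and
$t = s$. A section of~$\cG$ on~$W_0$ vanishes near $t = 0$. It therefore
vanishes on the connected set $W_0 \setminus \{0,1,s\}$, where $\cG$ is locally
constant, and in particular on the annulus. The same holds for~$W_\infty$. So
the boundary map is injective on the fibre, and $e_{n+1}$ has the required
property.

Letting $m \to \infty$, we see that $V_\alpha(s)$ has a non-zero
$G_k$-invariant vector for every $s \in k$ with $0 < |s| < |N|^6$. The same is
true of $V_{-\alpha}(s)$. By~\eqref{eqn:dual}, $V_\alpha(s)$ then also has
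$\eps^{-2}$ as a quotient.

To find the third constituent, note that by~(H2)
\[ \det \cH_\alpha \cong \cL_{\alpha_1+\alpha_2+\alpha_3}(1-s) \otimes \chi \]
for a character $\chi$ of~$G_{\Q(\zeta_N)}$. Take any place $v \nmid N\ell$ and
any $s \neq 0$ with $\ord_v(s) > 0$. The monodromy operator of $V_\alpha(s)$
at~$v$ is regular nilpotent, and its kernel is the invariant line found above.
So the constituents are $1$, $\eps^{-1}$, $\eps^{-2}$. As $1-s$ is locally an
$N$-th power, $\chi$ agrees with $\eps^{-3}$ at~$v$. Hence $\chi = \eps^{-3}$.
Since $1-s$ is an $N$-th power in~$k$ whenever $|s| < |N|^6$, this determines
the third constituent in all cases.

\begin{prop}\label{prop:cusp}
  If $s \in k$ and $0 < |s| < |N|^6$, then for every~$\ell$ the representation
  $V_\alpha(s)$ of~$G_k$ is upper triangular in a suitable basis, with diagonal
  characters $1$, $\eps^{-1}$, $\eps^{-2}$ in this order.
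\end{prop}


\section{Residual Images}\label{sec:images}

Let $K = L(\zeta_{828})$. This is a CM field containing $\sqrt{-1}$, $\zeta_9$
and~$\zeta_{23}$. Put $\gamma = (\frac1{23},\frac2{23},\frac3{23})$ and consider
the triples
\begin{gather*}
  \alpha^0 = (\tfrac16,\tfrac12,\tfrac56), \qquad
  \alpha^1 = (\tfrac16,\tfrac12,\tfrac56) + \gamma, \qquad
  \alpha^2 = (\tfrac23,0,\tfrac13) + \gamma, \\
  \alpha^3 = (\tfrac19,\tfrac49,\tfrac79) + \gamma, \qquad
  \alpha^4 = (\tfrac19,\tfrac49,\tfrac79).
\end{gather*}
Their denominators divide~$414$. Let
$(\ell_1,\ell_2,\ell_3,\ell_4) = (23,2,3,23)$. By~\eqref{eqn:congruence}, the
$\ell_i$-adic representations $V_{\alpha^{i-1}}(s)$ and $V_{\alpha^i}(s)$
of~$G_K$ have the same semisimplified reduction, which we
call~$\sigma_i(s)$. We need its image to be large. Let
$\Gamma_i \subset \PGL_3(\Fbar_{\ell_i})$ be the group generated by
$g_0$, $g_1$, $g_\infty$, for the triple $\alpha^0$ if $i = 1$ and for
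$\alpha^i$ otherwise. It is irreducible by Proposition~\ref{prop:regular}.

Let $E_s$ be a family of elliptic curves over
$\PP^1_\Q \setminus \{0,1,\infty\}$ with $j$-invariant $1728/s$. Then
$\Sym^2 H^1(E_s) \otimes \cL_{1/2}(1-s)$ has the local monodromy listed in~(H2)
for~$\alpha^0$. By Levelt's theorem \cite[Theorem~3.5]{BH} it is geometrically
isomorphic to~$\cH_{\alpha^0}$. Comparing determinants, we get
\begin{equation}\label{eqn:Clausen}
  V_{\alpha^0}(s) \cong \Sym^2 H^1(E_s) \otimes (\text{a character of finite order}).
\end{equation}
This is a form of Clausen's identity. We also see that $\Gamma_1 = \PSL_2(23)$.

For the other groups we use the classification of Mitchell~\cite{Mitchell} and
Hartley~\cite{Hartley}. A finite irreducible subgroup of $\PGL_3(\Fbar_\ell)$
whose order has a prime factor greater than~$7$ either is monomial, or
preserves a smooth conic, or is conjugate to a group between $\PSL_3(q)$ and
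$\PGL_3(q)$ or between $\PSU_3(q)$ and $\PGU_3(q)$, with $q$ a power of~$\ell$.
A semisimple pseudo-reflection preserving a smooth conic has order~$2$. One
lying in $\PGL_3(q)$ has order dividing $q-1$, and one lying in $\PGU_3(q)$ has
order dividing $q+1$.

For $i = 2, 3$, the pseudo-reflection $g_1$ has order~$23$. If $\Gamma_i$ were
monomial, then $g_1$ would be diagonal, and $g_\infty$ would permute the three
axes cyclically. Its eigenvalues would have equal cubes, which they do not.
Since $2$ and~$3$ are squares modulo~$23$ and $-1$ is not, the unitary case is
also excluded. So $\Gamma_i$ has socle $\PSL_3(q)$ with $23 \mid q-1$. For
$i = 4$, the element $g_0$ is unipotent of order~$23$, so $\Gamma_4$ is not
monomial, and $g_1$ has order~$3$. So $\Gamma_4$ has socle $\PSL_3(q)$ or
$\PSU_3(q)$ with $q \ge 23$.

Let $J$ be a subgroup of~$\Gamma_i$ of index~$d$ that does not contain the
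socle~$T$. We claim that the corresponding cover of~$\PP^1$ has genus at
least~$2$. By the Riemann--Hurwitz formula, this means that $g_0$, $g_1$,
$g_\infty$ together have fewer than $d$ cycles on $\Gamma_i/J$.

Let $i \ge 2$. By Liebeck and Saxl \cite[Theorem~1]{LS}, in a faithful
primitive action of an almost simple group with socle $\PSL_3(q)$ or
$\PSU_3(q)$, where $q \ge 23$, a non-trivial element fixes a proportion at most
$4/(3q)$ of the points. Apply this to $JT$, which is normal in~$\Gamma_i$, and
a maximal subgroup of~$JT$ containing~$J$. The same bound follows for
$\Gamma_i/J$. So an element of order~$m$ has at most $d(1/m + 4/69)$ cycles.
Our three elements have order at least~$3$ in~$\Gamma_i$, and one has
order~$23$. The total is thus at most $d(\frac23 + \frac1{23} + \frac4{23}) < d$.

Let $i = 1$. If $23$ divides~$\#J$, the cover dominates $X_0(23)$, which has
genus~$2$. Otherwise $\#J \le 24$ by Dickson's list, so $d \ge 253$. The
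elements $g_0$, $g_1$, $g_\infty$ have orders $23$, $2$, $3$. The first has no
fixed point, and the other two have at most $24$ and~$12$, these being the
orders of their centralisers. The total is at most
$d(\frac1{23} + \frac12 + \frac13) + 12 + 8 < d$. This proves the claim.

The projective image of $\sigma_i(s)$ is a subgroup of the finite arithmetic
monodromy group over~$K$, which normalises~$\Gamma_i$. If this subgroup meets
$\Gamma_i$ in~$J$, then it defines a model over~$K$ of the cover just
considered, and $s$ lifts to a $K$-point of that model. By Faltings' theorem,
the projective image therefore contains~$T$ for all but finitely many
$s \in K$.

For such~$s$, the image of $\sigma_i(s)$ is irreducible and contains an element
with distinct eigenvalues. It is also adequate in the sense of
\cite[Definition~2.20]{Thorne17}. For $\ell_i = 23$ this holds because
irreducible subgroups of $\GL_n(\Fbar_\ell)$ are adequate when $\ell \ge 2(n+1)$
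\cite[Appendix]{Thorne12}. For $\ell_i = 2, 3$, the image lies between
$\SL_3(q)$ and $\Fbar_{\ell_i}^\times \GL_3(q)$ with $q \ge 2^{11}$, and such
groups are adequate by \cite[Theorem~11.5]{GHT}.

\begin{prop}\label{prop:images}
  For all but finitely many $s \in K$, the image of each of
  $\sigma_1(s), \ldots, \sigma_4(s)$ is adequate and contains an element with
  distinct eigenvalues.
\end{prop}


\section{Automorphy}\label{sec:auto}

For a CM field~$k$, let $\cA(k)$ be the set of conjugate self-dual cuspidal
automorphic representations of $\GL_3$ over~$k$ that are regular algebraic of
weight~$0$. Each $\pi \in \cA(k)$ has a compatible system of representations
$r_\ell(\pi)$ of~$G_k$, pure of weight~$2$. They satisfy local-global
compatibility at places $v \nmid \ell$, and are crystalline with Hodge--Tate
weights $0$, $1$, $2$ at places $v \mid \ell$ where $\pi$ is unramified
\cite[Theorem~2.1.1]{BLGGT}.

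We use the ordinary automorphy lifting theorem of Boxer, Calegari, Gee and
Pilloni \cite[\S 5.7]{BCGP}, which builds on work of Geraghty~\cite{Ger} and
Thorne~\cite{Thorne17}, in the following special case.

\begin{thm}\label{thm:lift}
  Let $\ell$ be any prime and $k$ a CM field containing $\zeta_\ell$
  and~$\sqrt{-1}$. Let $\rho \colon G_k \to \GL_3(\Qbar_\ell)$ be continuous and
  almost everywhere unramified, with $\rho^c \cong \rho^\vee \otimes \eps^{-2}$.
  Suppose that
  \begin{enumerate}[\upshape (a)]
    \item at each $v \mid \ell$, $\rho$ is upper triangular with diagonal
          $1$, $\eps^{-1}$, $\eps^{-2}$;
    \item $\bar\rho(G_k)$ is adequate and contains an element with distinct
          eigenvalues;
    \item $\bar\rho \cong \bar{r}_\ell(\pi)$ for some $\iota$-ordinary
          $\pi \in \cA(k)$.
  \end{enumerate}
  Then $\rho \cong r_\ell(\pi')$ for some $\pi' \in \cA(k)$.
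\end{thm}

As usual, the auxiliary local conditions in such a theorem (split places,
unipotent ramification, locally trivial~$\bar\rho$) are reached by a soluble
base change that preserves $\bar\rho(G_k)$. No oddness condition appears
because the dimension is odd.

Let $s \in L \setminus \{0,1\}$ satisfy~(D1) and lie outside the finite set of
Proposition~\ref{prop:images}. We show by induction on~$i$ that there is
$\pi_i \in \cA(K)$ for which $r_\ell(\pi_i)$ is the semisimplification of
$V_{\alpha^i}(s)$. By compatibility, it suffices to check this for one~$\ell$.

The elliptic curve $E_s$ over the real quadratic field~$L$ is
modular~\cite{FLHS}. It has potentially multiplicative reduction above~$23$.
Its symmetric square~\cite{GJ} is therefore cuspidal, and stays so after the
abelian base change~\cite{AC} to~$K$. By~\eqref{eqn:Clausen}, a finite order
twist gives~$\pi_0$, which is conjugate self-dual by~\eqref{eqn:dual}.

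Suppose that $\pi_{i-1}$ has been found, and let $v \mid \ell_i$. Apply
Proposition~\ref{prop:cusp} at~$v$ with some $\ell \neq \ell_i$. It shows that
the component of $\pi_{i-1}$ at~$v$ has the cuspidal support of the Steinberg
representation. Being generic, it is the Steinberg representation. Since the
weight is~$0$, it follows that $\pi_{i-1}$ is $\iota$-ordinary at~$\ell_i$
\cite[\S 5]{Ger}. Now take $\ell = \ell_i$ and $\rho = V_{\alpha^i}(s)$ in
Theorem~\ref{thm:lift}. Conditions (a) and~(b) hold by
Propositions~\ref{prop:cusp} and~\ref{prop:images}, and (c) holds because
$\bar\rho \cong \sigma_i(s) \cong \bar{r}_\ell(\pi_{i-1})$. This
produces~$\pi_i$. After four steps we arrive at the triple we want.

\begin{prop}\label{prop:auto}
  For all but finitely many $s \in L \setminus \{0,1\}$
  satisfying~{\upshape (D1)}, there is $\pi \in \cA(K)$ such that $r_\ell(\pi)$
  is the semisimplification of $V_{\alpha^4}(s)$ for every~$\ell$.
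\end{prop}


\section{Level Lowering}\label{sec:lowering}

We need one more result from the literature.

\begin{thm}\label{thm:lower}
  Let $k$ be a CM field, unramified over its maximal real subfield at all
  finite places, and let $p \ge 11$ be unramified in~$k$. Let $\pi \in \cA(k)$
  be unramified above~$p$, with $\bar{r}_p(\pi)$ irreducible
  on~$G_{k(\zeta_p)}$. Let $\Sigma$ be a finite $c$-stable set of places not
  dividing~$p$. Suppose that $\pi$ has Iwahori-fixed vectors at the places
  in~$\Sigma$, and that $\bar{r}_p(\pi)$ is unramified outside $\Sigma$
  and~$p$. Then $\bar{r}_p(\pi) \cong \bar{r}_p(\pi')$ for some
  $\pi' \in \cA(k)$ that is unramified outside~$\Sigma$ and has Iwahori-fixed
  vectors at the places in~$\Sigma$.
\end{thm}

This is the Fontaine--Laffaille case of \cite[Theorem~4.4.1]{BLGGT}. The
assumption made there, that the places involved split over the real subfield,
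is removed in \cite[\S 5]{BG}.

Suppose that Theorem~\ref{thm:main} fails, and let $p$ and~$s$ be as in
Proposition~\ref{prop:descent}, with $p$ large. By (D1) and~(D2) the $2$-adic
valuation of~$s$ tends to infinity with~$p$, so Proposition~\ref{prop:auto}
applies. From here on $\alpha = \alpha^4$. Thus $N = 9$, and the description of
inertia in Section~\ref{sec:sheaves} is valid above $2$ and~$23$.

Fix a finite set~$S$ of rational primes, containing those that
divide~$6\Delta$, such that the ring of $S$-integers of~$L$ is principal.
By~(D3) there is $\beta \in L^\times$ with
$3 \ord_v(\beta) = \max\{0, -\ord_v(s)\}$ for all $v$ outside~$S$. Let $\kappa$
be the character $\cL_{1/3}(\beta)$ of~$G_K$; it satisfies $\kappa^3 = 1$ and
$\kappa^c = \kappa^{-1}$. Our Frey representations are
\[ \rho_\ell = V_\alpha(s) \otimes \kappa . \]
Up to semisimplification they are attached to some $\pi \in \cA(K)$.

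Let $v \nmid \ell$ lie outside~$S$. If $s$ meets~$1$ at~$v$, then $\rho_\ell$ is
unramified at~$v$ by~(D3), because the monodromy at~$1$ has order~$3$. If $s$
meets~$\infty$, then inertia acts on $V_\alpha(s)$ by the characters
$\cL_{\alpha_i}(\beta^{-3})$. These all equal~$\kappa^{-1}$, so $\rho_\ell$ is
again unramified. Thus $\rho_\ell$ can ramify at~$v$ only if $\ord_v(s) > 0$,
and then inertia acts through the $p$-th power of a unipotent element. Taking
$\ell \neq p$ and using~(D3), we see that $\pi$ is unramified above~$p$. Taking
$\ell = p$, we see that the reduction $\bar\rho$ of~$\rho_p$ is unramified
outside $S$ and~$p$. Here we reduce a lattice coming from~$\cH_\alpha$.

For a place $v$ above~$S$, choose $\ell \in \{5,7\}$ with $v \nmid \ell$. The
representation $\rho_\ell$ takes values in $\GL_3(\Z_\ell[\zeta_9])$. By
Grothendieck's monodromy theorem, inertia acts unipotently over the extension
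of~$K_v$ cut out by $\rho_\ell$ modulo~$\ell$. This extension has bounded
degree, so there are finitely many possibilities for it. By
\cite[Lemma~4.1.2]{CHT} there is a soluble CM extension $K_1/K$,
\emph{independent of~$p$}, over which inertia acts unipotently at all places
above~$S$. We now work over~$K_1$. As it contains $\sqrt{-1}$ and~$\sqrt{-3}$,
it is unramified over its real subfield at all finite places. The base change
of~$\pi$ is cuspidal, being a twist of Steinberg above~$23$, and it has
Iwahori-fixed vectors above~$S$. By~(D2), $\bar\rho$ is unramified above~$2$.

We claim that $\bar\rho$ is irreducible on $G_{K_1(\zeta_p)}$. By~(D2) and
Proposition~\ref{prop:regular}, the image of each inertia group above~$23$
contains a regular unipotent element. These inertia groups lie
in~$G_{K_1(\zeta_p)}$, so the restriction of $\bar\rho$ to that group is
indecomposable. By Clifford's theorem it is enough to prove irreducibility
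on~$G_{K_1}$.

Suppose instead that a character~$\psi$ is a subrepresentation or a quotient
of~$\bar\rho$. Put $\phi = \psi$ in the first case and
$\phi = \psi \bar\eps^{\,2}$ in the second. Then $\phi$ is unramified
outside~$p$. A regular unipotent element has just one invariant line and one
invariant plane. So Proposition~\ref{prop:cusp} shows that $\phi^3$ is trivial
on every decomposition group above~$23$. Above~$p$, Fontaine--Laffaille
theory~\cite{FL} expresses $\psi^{-1}$ on inertia as a product of fundamental
characters with exponents in $\{0,1,2\}$. The exponents for~$\phi^{-1}$ are
therefore all in $[0,2]$ or all in $[-2,0]$. Let $m$ be their sum over all
places above~$p$, so that $|m| \le 2[K_1:\Q]$. Evaluating $\phi^3$ on the
principal id\`ele~$23$ gives
\[ 23^{3m} \equiv 1 \pmod{p} . \]
For large~$p$ this forces $m = 0$. Then $\phi$ is unramified everywhere, and
$\phi^h = 1$, where $h$ is the class number of~$K_1$. Let $w$ be a place of~$K_1$
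above~$q_0$, of norm~$Q$. By~(D4) and Theorem~\ref{thm:Katz}, the eigenvalues
of Frobenius at~$w$ on $V_\alpha(s)$ are algebraic numbers of absolute
value~$Q$. They depend only on $s$ modulo~$w$, so they lie in a fixed finite
set. One of them, $\lambda$, satisfies $\lambda^{3h} \equiv 1$ or
$\lambda^{3h} \equiv Q^{6h}$ modulo a prime above~$p$. Neither congruence is an
equality, so $p$ is bounded. The claim follows.

We can now apply Theorem~\ref{thm:lower} over~$K_1$, with $\Sigma$ the set of
places above the \emph{odd} primes in~$S$. The resulting $\pi'$ has fixed
weight and bounded level, so it belongs to a finite set independent of~$p$. It
is unramified at a place $w \mid 2$; let $Q$ now denote the norm of this place.
The Frobenius eigenvalues $\lambda_1$, $\lambda_2$, $\lambda_3$ of $r_p(\pi')$
at~$w$ are algebraic numbers of equal absolute value, and hence
\[ \prod_{i \neq j} (\lambda_i - Q \lambda_j) \neq 0 . \]
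On the other hand, Proposition~\ref{prop:cusp} shows that two of the Frobenius
eigenvalues of $\bar\rho$ at~$w$ have ratio~$Q$. So this product is divisible
by a prime above~$p$. As the product takes finitely many values, $p$ is
bounded, contrary to Proposition~\ref{prop:descent}. Theorem~\ref{thm:main} is
proved.


\section{Counting the Forms}\label{sec:count}

Consider the classes of irreducible forms of negative discriminant that have a
representative~$F$ satisfying~\eqref{eqn:cong}, and for which
$q^2 \nmid \Delta$ for all primes $q \neq 3, 23$. They make up a positive
proportion of all classes, by the Davenport--Heilbronn theorem with congruence
conditions and its sieve; see \cite{DH} and~\cite{BST}. These forms are
primitive, and Theorem~\ref{thm:main} applies to them.

It remains to check local solubility. If $F$ has a simple zero in
$\PP^1(\F_q)$, then by Hensel's lemma it takes the value $q^n$ at a coprime pair
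in~$\Z_q^2$. This covers $q = 2$, $3$, $23$, and also the other primes
dividing~$\Delta$, since a triple zero would force $q^2 \mid \Delta$. For any
prime~$q$ not yet covered, $q \ge 5$ and $F$ is irreducible modulo~$q$. The
smooth plane cubic $F(x,y) = t^3$ then has an $\F_q$-point, necessarily with
$t \neq 0$. After scaling and lifting, $F$ represents~$1$ over~$\Z_q$. This
establishes Corollary~\ref{cor:main}.


\begin{thebibliography}{99}

\bibitem{AB} S.~Akhtari and M.~Bhargava, \emph{A positive proportion of Thue
equations fail the integral Hasse principle}, Amer. J. Math. \textbf{141}
(2019).

\bibitem{AC} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and
the advanced theory of the trace formula}, Ann. of Math. Stud. \textbf{120},
Princeton, 1989.

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor,
\emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179}
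(2014), 501--609.

\bibitem{BG} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation rings
and global lifts}, Algebra Number Theory \textbf{13} (2019), 333--378.

\bibitem{BD} M.~A.~Bennett and S.~R.~Dahmen, \emph{Klein forms and the
generalized superelliptic equation}, Ann. of Math. \textbf{177} (2013),
171--239.

\bibitem{Berk} V.~G.~Berkovich, \emph{\'Etale cohomology for non-Archimedean
analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993), 5--161.

\bibitem{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric
function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

\bibitem{BST} M.~Bhargava, A.~Shankar and J.~Tsimerman, \emph{On the
Davenport--Heilbronn theorems and second order terms}, Invent. Math.
\textbf{193} (2013), 439--499.

\bibitem{BCGP} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, \emph{Modularity
theorems for abelian surfaces}, arXiv:2502.20645.

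\bibitem{BCDT} C.~Breuil, B.~Conrad, F.~Diamond and R.~Taylor, \emph{On the
modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer.
Math. Soc. \textbf{14} (2001), 843--939.

\bibitem{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some
$l$-adic lifts of automorphic mod~$l$ Galois representations}, Publ. Math.
IH\'ES \textbf{108} (2008), 1--181.

\bibitem{Darmon} H.~Darmon, \emph{Rigid local systems, Hilbert modular forms,
and Fermat's last theorem}, Duke Math. J. \textbf{102} (2000), 413--449.

\bibitem{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m = F(x,y)$
and $Ax^p + By^q = Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995),
513--543.

\bibitem{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of
discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A \textbf{322}
(1971), 405--420.

\bibitem{FL} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de
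repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15}
(1982), 547--608.

\bibitem{FLHS} N.~Freitas, B.~V.~Le~Hung and S.~Siksek, \emph{Elliptic curves
over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015),
159--206.

\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic
representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{11} (1978), 471--542.

\bibitem{Ger} D.~Geraghty, \emph{Modularity lifting theorems for ordinary
Galois representations}, Math. Ann. \textbf{373} (2019), 1341--1427.

\bibitem{GP} F.~Golfieri and A.~Pacetti, \emph{Hypergeometric motives and the
generalized Fermat equation}, preprint, 2024.

\bibitem{GHT} R.~Guralnick, F.~Herzig and P.~H.~Tiep, \emph{Adequate subgroups
and indecomposable modules}, J. Eur. Math. Soc. \textbf{19} (2017), 1231--1291.

\bibitem{HSBT} M.~Harris, N.~Shepherd-Barron and R.~Taylor, \emph{A family of
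Calabi--Yau varieties and potential automorphy}, Ann. of Math. \textbf{171}
(2010), 779--813.

\bibitem{Hartley} R.~W.~Hartley, \emph{Determination of the ternary
collineation groups whose coefficients lie in the $GF(2^n)$}, Ann. of Math.
\textbf{27} (1925), 140--158.

\bibitem{Katz} N.~M.~Katz, \emph{Exponential sums and differential equations},
Ann. of Math. Stud. \textbf{124}, Princeton, 1990.

\bibitem{KO} A.~Kraus and J.~Oesterl\'e, \emph{Sur une question de B.~Mazur},
Math. Ann. \textbf{293} (1992), 259--275.

\bibitem{LS} M.~W.~Liebeck and J.~Saxl, \emph{Minimal degrees of primitive
permutation groups, with an application to monodromy groups of covers of
Riemann surfaces}, Proc. London Math. Soc. \textbf{63} (1991), 266--314.

\bibitem{Mazur} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent.
Math. \textbf{44} (1978), 129--162.

\bibitem{Mitchell} H.~H.~Mitchell, \emph{Determination of the ordinary and
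modular ternary linear groups}, Trans. Amer. Math. Soc. \textbf{12} (1911),
207--242.

\bibitem{Ribet} K.~A.~Ribet, \emph{On modular representations of
$\mathrm{Gal}(\Qbar/\Q)$ arising from modular forms}, Invent. Math.
\textbf{100} (1990), 431--476.

\bibitem{Serre} J.-P.~Serre, \emph{Sur les repr\'esentations modulaires de
degr\'e $2$ de $\mathrm{Gal}(\Qbar/\Q)$}, Duke Math. J. \textbf{54} (1987),
179--230.

\bibitem{Thorne12} J.~A.~Thorne, \emph{On the automorphy of $l$-adic Galois
representations with small residual image}, with an appendix by R.~Guralnick,
F.~Herzig, R.~Taylor and J.~A.~Thorne, J. Inst. Math. Jussieu \textbf{11}
(2012), 855--920.

\bibitem{Thorne17} J.~A.~Thorne, \emph{A $2$-adic automorphy lifting theorem
for unitary groups over CM fields}, Math. Z. \textbf{285} (2017), 1--38.

\end{thebibliography}

\end{document}
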